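\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bm}{\mathbf m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\aver}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Regularity threshold and flexibility\\ in Ultrasound Modulated EIT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In ultrasound modulated electrical impedance tomography one seeks a conductivity $\sigma$ from the power density $H=\sigma|\nabla u|^2$, where $\nabla\cdot\sigma\nabla u=0$. A single measurement, together with the Cauchy data of $u$, leads to a quasilinear wave equation, the $0$-Laplacian. We find the H\"older exponent at which uniqueness for this problem breaks down. In every dimension $n\geq2$, a measurement with $H>0$ determines a Lipschitz conductivity in the whole domain. In contrast, for every non-constant boundary voltage there are two conductivities, H\"older continuous of every order below one, with identical data.

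For $n\geq3$ and small H\"older exponents, uniqueness fails at every smooth conductivity. We prove an $h$-principle for the $0$-Laplacian. It implies that the data of any smooth conductivity are reproduced exactly by conductivities of class $C^{1/50}$ that approximate in measure an arbitrary prescribed image. When $H>0$, a smooth conductivity has no such competitor in $C^\alpha$ for $\alpha>\frac13$.
\end{abstract}

\section{Introduction}

Ultrasound modulated electrical impedance tomography (UMEIT), or acousto-electric tomography, was designed to cure the low resolution of electrical imaging \cite{ABCTF,KK,ZW}. An acoustic wave slightly changes the conductivity of the body, and the resulting change in the electrical boundary data reveals how much power is dissipated at each interior point. The conductivity must then be recovered from this internal information.

\paragraph{The problem with one measurement.}
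Let $X\subset\Rm^n$, $n\geq2$, be a bounded connected open set with smooth boundary. A voltage $f$ produces the potential $u$ and the power density $H$ given by
\begin{equation}\label{eq:elliptic}
\nabla\cdot\sigma\nabla u=0\ \mbox{ in }X,\qquad u=f\ \mbox{ on }\partial X,\qquad H=\sigma|\nabla u|^2 .
\end{equation}
Bal \cite{Bal} studied whether one function $H$, supplemented by the Cauchy data of $u$, determines $\sigma$. Eliminating $\sigma$ gives the $0$-Laplace equation
\begin{equation}\label{eq:0Lap}
\nabla\cdot\big(HF(\nabla u)\big)=0,\qquad F(p)=\frac{p}{|p|^2},
\end{equation}
which is hyperbolic, with $\nabla u$ as the direction of time. For smooth coefficients, \cite{Bal} proves uniqueness and stability in the domain of influence of the space-like part of $\partial X$, and global results in special geometries. It also shows that the linearized problem need not be injective if the Neumann data are discarded.

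Most other work uses redundant information. Reconstructions from several voltages are obtained in \cite{BBMT,CFGK}, and complex geometric optics solutions are used in \cite{Koc}. The linearization is analyzed in \cite{Bal2,BHK,KS}. One measurement of $\sigma|\nabla u|^p$ is treated in \cite{MS} for $0<p\leq1$, where the problem is not hyperbolic. Conductivities of practical interest are rough \cite{AJJK}, and it is natural to ask how much regularity the one-measurement problem requires. To our knowledge, no pair of distinct conductivities with the same power density and the same full Cauchy data has appeared in the literature for a non-constant voltage.

\paragraph{The Lipschitz threshold.}
On the H\"older scale, the answer is exactly Lipschitz continuity, in every dimension. If $H>0$ on $\bar X$, two Lipschitz conductivities with the same data coincide in all of $X$ (Theorem \ref{thm:unique}). On the other hand, for every $X$ and every non-constant $f$, there are two distinct conductivities with the same data that belong to $C^\alpha(\bar X)$ for all $\alpha<1$ (Theorem \ref{thm:pairs}). They have $H>0$ when, for instance, $f=x_1$. The situation differs from that of the Calder\'on problem with all boundary data, where uniqueness persists below Lipschitz regularity in dimension two \cite{AP} and, by a recent preprint \cite{Liu}, in dimension three.

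\paragraph{Flexibility in dimension three and higher.}
The pairs just described are special, and both members are rough. Our main result, Theorem \ref{thm:main}, shows that for $n\geq3$ non-uniqueness is the rule. Take any smooth $\sigma$, any non-constant $f$, and any positive continuous function $\sigma_1$. Then there is a conductivity of class $C^{1/50}$ that has exactly the data of $\sigma$ and is as close to $\sigma_1$ as we wish outside a set of arbitrarily small measure. There are also conductivities with these data that differ from $\sigma$ only in a given ball, by an arbitrarily small amount in $C^{1/50}$. The exponent cannot be raised above $\frac13$: if $H>0$, a smooth conductivity is determined by its data among all $C^\alpha$ conductivities with $\alpha>\frac13$ (Theorem \ref{thm:unique}). The inverse problem thus has a flexible regime and a rigid regime, as do isometric embeddings and the Euler equations.

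\paragraph{Methods.}
The uniqueness theorem combines a sweeping argument with the theorem of Colombini and M\'etivier \cite{CM} on log-Lipschitz wave operators, or with the commutator estimate of Constantin, E and Titi \cite{CET}. For the almost Lipschitz pairs, a generating function reduces the planar nonlinear problem exactly to finding a compactly supported solution of a linear wave equation. We build one using parametric resonance, as in \cite{CZ,CDS,CJS}, and a transfer between successive frequencies in the manner of Pli\'s \cite{Plis}. Unlike the example of \cite{CJS}, ours may not contain any lower order term.

The flexibility result is proved by convex integration, following Nash \cite{Nash} and De Lellis and Sz\'ekelyhidi \cite{DS}. This method has produced non-unique continuous solutions of certain hyperbolic systems in one dimension \cite{CVY} and non-unique H\"older solutions in elastodynamics \cite{MQ1,MQ2}. Iteration by volume-preserving diffeomorphisms appears in \cite{EPP}. The specific obstacle for the scalar equation \eqref{eq:0Lap} is that every admissible plane wave resonates with its own second harmonic. This is the mechanism of shock formation, and it creates an error as large as the one that the wave is meant to cancel. We therefore use a growing number of weak waves at each step. Their useful averages add up, while their second harmonics nearly cancel by the random sign argument of Salem and Zygmund \cite{SZ}. Interactions between different waves are non-resonant and are removed by a normal form correction, in the spirit of \cite{Shatah}.

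\medskip

Section \ref{sec:relax} fixes the setting and introduces a relaxation of \eqref{eq:0Lap}. Section \ref{sec:threshold} establishes the Lipschitz threshold. Section \ref{sec:flex}, whose proofs are independent of section \ref{sec:threshold}, contains the $h$-principle and the main theorem.

\section{The non-linear equation and its relaxation}\label{sec:relax}

\paragraph{Measurements.}
Throughout, $f\in C^\infty(\partial X)$. A \emph{conductivity} is a positive function on $\bar X$ that belongs to $C^\alpha(\bar X)$ for some $\alpha\in(0,1)$. The weak solution of \eqref{eq:elliptic} is then in $C^{1,\alpha}(\bar X)$ \cite[Theorem 8.34]{GT}. As in \cite{Bal}, the data are
\[
\cM_f(\sigma)=\big(H,\ \partial_\nu u|_{\partial X},\ \sigma|_{\partial X}\big).
\]
If $\sigma$ is smooth and $f$ is not constant, then $H>0$ almost everywhere \cite{HHHN}.

Let $\Omega\Subset X$ be open, with $H>0$ on $\bar\Omega$. Suppose that $\tilde u\in C^{1,\alpha}(\Omega)$ has no critical point, solves \eqref{eq:0Lap} weakly in $\Omega$, and equals $u$ outside a compact subset of $\Omega$. Then
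\begin{equation}\label{eq:newsigma}
\tilde\sigma=H/|\nabla\tilde u|^{2}\ \mbox{ in }\Omega,\qquad \tilde\sigma=\sigma\ \mbox{ in }\bar X\setminus\Omega
\end{equation}
is a conductivity with potential $\tilde u$, extended by $u$. In particular $\cM_f(\tilde\sigma)=\cM_f(\sigma)$.

\paragraph{States.}
Let $\Omega$ be a bounded open set and let $H$ be smooth and positive near $\bar\Omega$. A \emph{state} is a pair $(u,Y)$ of a function and a vector field, smooth near $\bar\Omega$, such that
\begin{equation}\label{eq:state}
\nabla\cdot(HY)=0,\qquad Y\cdot\nabla u=1 .
\end{equation}
Thus $HY$ is a conserved current that dissipates the correct power, but it need not be parallel to $\nabla u$. If it is parallel, then $Y=F(\nabla u)$ and $u$ solves \eqref{eq:0Lap}.

Let $\cG(\Omega)$ be the group of smooth diffeomorphisms of $\Omega$ that preserve the measure $H\,dx$ and equal the identity outside a compact subset. Conditions \eqref{eq:state} say that the flow of $Y$ preserves $H\,dx$ and that $du(Y)=1$. They are therefore preserved by the pull-back
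\[
\Phi^*(u,Y)=\big(u\circ\Phi,\ (D\Phi)^{-1}\,Y\circ\Phi\big),\qquad \Phi\in\cG(\Omega).
\]
All states are locally equivalent:

\begin{lemma}\label{lem:normal}
Near each point, a state admits positively oriented coordinates $y$ in which $u=y_1$, $Y=\partial_{y_1}$ and $H\,dx=dy$.
\end{lemma}
\begin{proof}
Take $y_1=u$. Choose coordinates $y_2,\dots,y_n$ on a level set of $u$ and extend them as constants along the orbits of $Y$. Then $Y=\partial_{y_1}$ and $H\,dx=h\,dy$, where $h>0$ does not depend on $y_1$ by \eqref{eq:state}. Replace $y_2$ by a primitive of $\pm h$ with respect to $y_2$.
\end{proof}

\section{The Lipschitz threshold}\label{sec:threshold}

\subsection{Global uniqueness}

A function is log-Lipschitz if it has the modulus of continuity $Cr(1+|\log r|)$. We use the local uniqueness theorem of \cite[Section 1]{CM} in the following form. Let $\mathfrak g$ be a real symmetric log-Lipschitz matrix of signature $(1,n-1)$ near a point $x^*$. Let $\varphi$ be smooth, with $\mathfrak g\nabla\varphi\cdot\nabla\varphi>0$ at $x^*$. If an $H^1$ solution of $\nabla\cdot\mathfrak g\nabla v=0$ near $x^*$ vanishes where $\varphi<\varphi(x^*)$, then it vanishes in a neighborhood of $x^*$.

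\begin{theorem}[Global uniqueness]\label{thm:unique}
Let $n\geq2$. Assume that $\cM_f(\sigma)=\cM_f(\tilde\sigma)$ and that $H>0$ on $\bar X$. Then $\sigma=\tilde\sigma$ in each of the following cases:
\begin{itemize}
\item[(a)] $\sigma$ and $\tilde\sigma$ are Lipschitz on $\bar X$;
\item[(b)] $\sigma\in C^\infty(\bar X)$ and $\tilde\sigma\in C^\alpha(\bar X)$ with $\alpha>\frac13$.
\end{itemize}
\end{theorem}

\begin{proof}
In case (a), $\Delta u=-\nabla\log\sigma\cdot\nabla u$ is bounded. The usual bounds on the first two derivatives of the Green function show that $\nabla u$ is log-Lipschitz on $\bar X$. The same holds for $\nabla\tilde u$ and $H$. In both cases we extend $u$ and $H$ to a neighborhood of $\bar X$ with the same regularity, keeping $H>0$ and $\nabla u\neq0$.

The function $v=\tilde u-u$ has zero Cauchy data, and we extend it by zero. Its gradient is log-Lipschitz in case (a) and $C^\alpha$ in case (b). Put
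\[
G(x,q)=H(x)\big(F(\nabla u(x)+q)-F(\nabla u(x))\big).
\]
The continuous field $G(x,\nabla v)$ equals $\tilde\sigma\nabla\tilde u-\sigma\nabla u$ in $X$ and vanishes elsewhere. Hence
\begin{equation}\label{eq:diff}
\nabla\cdot G(x,\nabla v)=0\quad\mbox{in a neighborhood of }\bar X .
\end{equation}

Suppose that $K=\supp v$ is not empty, and let $x^0$ minimize $u$ on $K$. Since $v=0$ on $\{u<u(x^0)\}$ and $\nabla u(x^0)\ne0$, we have $\nabla v(x^0)=0$. With $\be=\nabla u(x^0)/|\nabla u(x^0)|$, we also have $\be\cdot(x-x^0)\geq-o(|x-x^0|)$ on $K$. On the ball $B=B(x^0,r)$ define
\[
\varphi(x)=\be\cdot(x-x^0)+\frac{|x-x^0|^2}{10r},\qquad\mbox{so that}\quad|\nabla\varphi-\be|\leq\tfrac15 .
\]
For small $r$, $\varphi\geq r/20$ on $K\cap\partial B$. The minimum $m\leq0$ of $\varphi$ on $K\cap\bar B$ is thus attained at an interior point $x^*$. We show that $v=0$ near $x^*$, which contradicts $x^*\in K$. It follows that $u=\tilde u$, and then $\sigma=\tilde\sigma$.

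In case (a), equation \eqref{eq:diff} reads $\nabla\cdot\mathfrak g\nabla v=0$ in $B$, with
\[
\mathfrak g=-H\int_0^1DF(\nabla u+s\nabla v)\,ds .
\]
For small $r$ this symmetric matrix is log-Lipschitz and uniformly close to $\sigma(x^0)(2\be\otimes\be-I)$. The theorem quoted above applies.

In case (b), write $G=\nabla_qW$, where
\[
W(x,q)=H\big(\log|\nabla u+q|-\log|\nabla u|-F(\nabla u)\cdot q\big).
\]
Set $P(x,q)=W\be-(\be\cdot q)G$. For a smooth function $w$ with small gradient,
\begin{equation}\label{eq:noether}
\nabla\cdot P(x,\nabla w)=(\be\cdot\nabla_xW)(x,\nabla w)-(\be\cdot\nabla w)\,\nabla\cdot G(x,\nabla w).
\end{equation}
We apply this to the mollification $v_\eta$ of $v$ by an even kernel at scale $\eta$. By \eqref{eq:diff}, $\nabla\cdot G(x,\nabla v_\eta)=\nabla\cdot r_\eta$, where
\[
r_\eta=G(x,\nabla v_\eta)-\big(G(\cdot,\nabla v)\big)_\eta=O(\eta^{2\alpha})
\]
by Taylor's formula. Since $\nabla^2v_\eta=O(\eta^{\alpha-1})$ and $3\alpha>1$, an integration by parts shows that the last term in \eqref{eq:noether} tends to zero as a distribution. Therefore
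\[
|\nabla\cdot P(x,\nabla v)|\leq C|\nabla v|^2\quad\mbox{in }B.
\]
The quadratic part of $P(x^0,q)$ is $\sigma(x^0)\big(\frac12|q|^2\be-(\be\cdot q)q'\big)$, where $q'=q-(\be\cdot q)\be$. So $P(x,\nabla v)\cdot\nabla\varphi\geq\frac14\sigma(x^0)|\nabla v|^2$ in $B$ for small $r$. For $0<s<r/20$, the function $(m+s-\varphi)_+$ vanishes near $K\cap\partial B$. Testing against it gives
\[
\int_{B\cap\{\varphi<m+s\}}|\nabla v|^2dx\leq Cs\int_{B\cap\{\varphi<m+s\}}|\nabla v|^2dx .
\]
For small $s$, $v$ is therefore constant on this convex neighborhood of $x^*$. The constant is zero because $v=0$ where $\varphi<m$.
\end{proof}

The hypothesis $H>0$ can be read off the data. For $n\geq3$ it cannot be guaranteed in advance by the choice of $f$ \cite{ABD}.

\subsection{Non-uniqueness below Lipschitz regularity}

Let $\cC$ be the class of functions that have, for every $\mu>0$, the modulus of continuity $C_\mu r|\log r|^{1+\mu}$ for small $r$. Such functions are H\"older continuous of every order $\alpha<1$.

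\begin{theorem}[Non-uniqueness]\label{thm:pairs}
Let $n\geq2$ and let $f$ be non-constant. There are conductivities $\sigma\neq\tilde\sigma$ of class $\cC$, smooth and equal near $\partial X$, such that $\cM_f(\sigma)=\cM_f(\tilde\sigma)$. If the harmonic extension of $f$ has no critical point in $\bar X$, they can be chosen with $H>0$ on $\bar X$.
\end{theorem}

The proof rests on a linear statement.

\begin{proposition}\label{prop:wave}
There are a real function $S\in C^3(\Rm^2)$, not identically zero and supported in $[-1,1]^2$, and a real function $a\in\cC$, equal to $1$ outside $[-2,2]^2$, such that
\[
\partial_t^2S=a(t,s)\,\partial_s^2S .
\]
Moreover, $\|S\|_{C^3}+\|a-1\|_{C^{1/2}}$ can be made arbitrarily small.
\end{proposition}

\begin{proof}
Let $k_0$ be large. For $k\geq k_0$ put
\[
\lambda_k=\exp(2^k),\qquad \kappa_k=k^32^k,\qquad I_k=[t_{k-1},t_k],\quad\mbox{where } t_k=1-\tfrac1k .
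\]
Constants are independent of $k$ and $k_0$. A quantity is \emph{negligible} if it is $O(\lambda_k^{-M})$ for every $M$. Since $\lambda_{k+1}=\lambda_k^2$, it remains so after multiplication by a power of $\lambda_{k+1}$.

\emph{Localized oscillations.} We construct an even function $b$ that vanishes on $[0,t_{k_0-1}]\cup[1,\infty)$, and we set $q=1+b$. Let $T_k$ be the even solution of
\[
T_k''+\lambda_k^2qT_k=0,\qquad T_k(0)=1 .
\]
Writing $T_k=\rho_k\cos\theta_k$ and $T_k'=-\lambda_k\rho_k\sin\theta_k$, we have
\begin{equation}\label{eq:prufer}
\theta_k'=\lambda_k(1+b\cos^2\theta_k),\qquad(\log\rho_k)'=\tfrac12\lambda_kb\sin2\theta_k .
\end{equation}
Let $0\le\chi_k\le1$ be a fixed bump function, rescaled so that it is supported in the interior of the first half of $I_k$ and equals $1$ on an interval of length $|I_k|/4$. Once $b$ is known on $[0,t_{k-1}]$, we define it on $I_k$ by
\[
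b=-\kappa_k\lambda_k^{-1}\chi_k\sin2\theta_k ,
\]
where $\theta_k$ solves the equation obtained by inserting this formula in \eqref{eq:prufer}. By induction on $m$,
\begin{equation}\label{eq:b}
|b^{(m)}|\leq C_m\kappa_k\lambda_k^{m-1}\quad\mbox{on }I_k .
\end{equation}
Thus $|b(t)-b(t')|\leq C\kappa_k\min(|t-t'|,\lambda_k^{-1})$ on $I_k$. Now $b$ vanishes near the ends of each $I_k$, and $\kappa_k\leq C_\mu(\log\lambda_k)^{1+\mu}$. Hence $b\in\cC$, and $\|b\|_{C^{1/2}}\to0$ as $k_0\to\infty$. We may assume that $|b|\leq\frac1{10}$.

We claim that
\begin{equation}\label{eq:rho}
C^{-1}\leq\rho_k\leq C\quad\mbox{on }[0,t_{k-1}].
\end{equation}
In the variable $\int_0^tq^{1/2}$, the function $y=q^{1/4}T_k$ solves $\ddot y+(\lambda_k^2+\pi_0)y=0$. By \eqref{eq:b}, the potential satisfies $|\pi_0|\leq C(|b''|+|b'|^2)\leq C\lambda_k$ on this interval. So $y^2+\lambda_k^{-2}\dot y^2$ has a bounded logarithmic derivative. It is comparable to $\rho_k^2$, which proves the claim.

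On $I_k$, the function $\log\rho_k$ is non-increasing. Over the first half of $I_k$ it drops by $\frac12\kappa_k\int\chi_k\sin^22\theta_k\geq ck2^k$. Hence $T_k$ and all its derivatives are negligible on the second half, where $q=1$.

\emph{Truncation.} Let $h=1/(10\lambda_{k+1})$. In the second half of $I_k$, at distance at least $|I_k|/8$ from the ends of that half, choose $r_k$ with $\theta_{k+1}(r_k)\in\pi\mathbb Z$. Let $Q_k$ be the product of $T_k$ with an even cutoff at scale $h$ that equals $1$ on $[0,r_k]$ and $0$ beyond $r_k+h$. Then
\[
E_k=q^{-1}Q_k''+\lambda_k^2Q_k
\]
is supported in $\{r_k\leq|t|\leq r_k+h\}$ and is negligible with all its derivatives. For the operator $P=q(t)^{-1}\partial_t^2-q(s)^{-1}\partial_s^2$ we have
\[
P\big(Q_k(t)Q_k(s)\big)=E_k(t)Q_k(s)-E_k(s)Q_k(t).
\]

We now move this error away from the zeros of $T_{k+1}$. Let $\mathcal N$ be the set of those zeros in $[-r_k,r_k]$. By \eqref{eq:prufer}, they are at distance at least $10h$ from each other and from $\pm r_k$. For $z\in\mathcal N$, solve
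\[
Pw_z=E_k(t)Q_k(s)\ \mbox{ for }|s-z|\leq2h,\qquad w_z=\partial_sw_z=0\ \mbox{ at }s=z,
\]
with $s$ as the evolution variable. The speed is at most $2$, so $w_z$ is supported in $\{||t|-r_k|\leq5h\}$, where $q(t)=1$. After rescaling by $h$, all derivatives of the coefficients are bounded uniformly in $k$ and $z$, by \eqref{eq:b}. Standard energy estimates then show that $w_z$ is negligible with all its derivatives.

Take $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
\[
W_k=\sum_{z\in\mathcal N}\psi\Big(\frac{s-z}h\Big)w_z,\qquad
S_k(t,s)=Q_k(t)Q_k(s)-W_k(t,s)-W_k(s,t).
\]
The function $S_k$ is supported in $[-t_k,t_k]^2$, equals $T_k(t)T_k(s)$ on $[-t_{k-1},t_{k-1}]^2$, and satisfies $\|S_k\|_{C^m}\leq C\lambda_k^m$ for $m\leq3$. Exchanging $t$ and $s$ changes the sign of $P$. So $PS_k$ is negligible in $C^1$, and is supported in the union $\Gamma_k$ of
\[
\{||t|-r_k|\leq5h,\ \ |s|\leq r_k+h,\ \ \dist(s,\mathcal N)\geq h\}
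\]
and its reflection in the diagonal. By \eqref{eq:prufer}, \eqref{eq:rho} and the choice of $r_k$, we have $|T_{k+1}(t)T_{k+1}(s)|\geq c$ on $\Gamma_k$.

\emph{Summation.} Let $S=\sum_{k\geq k_0}\lambda_k^{-4}S_k$, so that $\|S\|_{C^3}\leq C/\lambda_{k_0}$. Consider the series for $\partial_s^2S$ on $\Gamma_k$. The terms of index less than $k$ vanish, and the term of index $k$ is negligible. The term of index $k+1$ has modulus at least $c\lambda_{k+1}^{-2}$, and the rest is $O(\lambda_{k+2}^{-2})$. Therefore
\[
|\partial_s^2S|\geq c\lambda_{k+1}^{-2}\quad\mbox{on }\Gamma_k ,
\]
and in particular $S\not\equiv0$. The function $m_k=\lambda_k^{-4}PS_k/\partial_s^2S$, extended by zero outside $\Gamma_k$, is thus negligible in $C^1$. With $m=\sum m_k$ we get $PS=m\,\partial_s^2S$. This is the required equation, with $a=q(t)\big(q(s)^{-1}+m\big)$. Finally, we cut off $a-1$ outside $[-1,1]^2$, where $S=0$.
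\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
\emph{A pair in the plane.} With $S$ and $a$ as above, define
\[
(U,V)=(t,\ s+S_t),\qquad(\tilde U,\tilde V)=(t+S_s,\ s),
\]
where subscripts denote derivatives. Both maps have Jacobian $J=1+S_{ts}>0$. The matrix
\[
\gamma=\begin{pmatrix}1&-S_{tt}/J\\-S_{tt}/J&a\end{pmatrix}
\]
is positive definite and satisfies
\begin{equation}\label{eq:orth}
\gamma\nabla U\cdot\nabla V=0,\qquad\gamma\nabla\tilde U\cdot\nabla\tilde V=aS_{ss}-S_{tt}=0 .
\end{equation}
The Beltrami coefficient of the metric $\gamma^{-1}$ is supported in $[-2,2]^2$ and is small in $C^{1/2}$. The Neumann series for the principal solution of the Beltrami equation \cite{AIM} therefore provides isothermal coordinates $z=(z_1,z_2)$. The map $(t,s)\mapsto z$ is a diffeomorphism of the plane that is $C^1$-close to the identity, and it is conformal outside $[-2,2]^2$.

In these coordinates, \eqref{eq:orth} says that $\nabla_zV$ is the rotation of $\sigma_0\nabla_zU$ by $\frac\pi2$, where
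\[
\sigma_0=\frac{|\nabla_zV|}{|\nabla_zU|}=\Big(\frac{\gamma\nabla V\cdot\nabla V}{\gamma\nabla U\cdot\nabla U}\Big)^{1/2}.
\]
The last expression shows that $\sigma_0\in\cC$. It follows that $\nabla_z\cdot\sigma_0\nabla_zU=0$, and that $\sigma_0|\nabla_zU|^2$ is the Jacobian of $(U,V)$ with respect to $z$. Define $\tilde\sigma_0$ likewise. Since the two Jacobians agree,
\[
\sigma_0|\nabla_zU|^2=\tilde\sigma_0|\nabla_z\tilde U|^2,\qquad\mbox{while}\quad\tilde U-U=S_s\not\equiv0 .
\]
We dilate $z$, $U$ and $\tilde U$ by the same factor. We may then assume that, outside a compact subset of $\{|z|<\frac1{20}\}$, $\sigma_0=\tilde\sigma_0=1$ and $U=\tilde U$ is smooth. The norm $\|U-z_1\|_{C^1}$ is as small as we please.

\emph{Insertion in $X$.} Let $u_0$ be the harmonic extension of $f$, extended further to a function in $C_c^\infty(\Rm^n)$. Almost every orbit of $\nabla u_0$ leaves $\bar X$ in both directions of time. Indeed, let $A$ be the set of points whose forward orbit stays in $\bar X$. The time-one map $\Theta$ sends $A$ into itself and preserves volume on it, so $\int_A(u_0\circ\Theta-u_0)\,dx=0$. The integrand is positive except at critical points, hence $A$ is a null set. The backward direction is the same.

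Choose a point of $X$ on such an orbit. After a rigid motion and an affine change of $f$, this point is $0$, with $u_0(0)=0$ and $\nabla u_0(0)=\be_1$. Let $B_r$ be the ball of radius $r$ about $0$. For $x=(x_1,x')$ and small $r$, set
\[
z(x)=\Big(\frac{x_1}r,\ \frac{|x'|}r-\frac12\Big),\qquad D_\varrho=\{|z(x)|<\varrho\},
\]
so that $D_{1/3}\subset B_r$. Let $\psi_0\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Let $\psi_1\in C_c^\infty(\{|z|<\frac13\})$ equal $1$ for $|z|\leq\frac14$. Define
\[
u=u_0+\psi_0(x/r)(x_1-u_0)+r\psi_1(z)\big(U(z)-z_1\big),\qquad
\sigma_*=\sigma_0(z)\,|x'|^{(2-n)\psi_1(z)} .
\]
We may assume that $|\nabla u-\be_1|\leq\frac1{100}$ on $B_{10r}\subset X$. On $D_{1/4}$ we have $u=rU(z)$ and $\sigma_*=\sigma_0(z)|x'|^{2-n}$, so $\nabla\cdot\sigma_*\nabla u=0$ there. Thus $\varpi=-\sigma_*^{-1}\nabla\cdot\sigma_*\nabla u$ is smooth in $X$ and supported in $B_{2r}\setminus D_{1/4}$. We extend it by zero.

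Let $\Xi$ be a smooth vector field that equals $\nabla u$ outside $D_{1/20}$ and satisfies $|\Xi-\be_1|\leq\frac1{100}$ on $B_{10r}$. Consider its orbits through the disc $\Sigma=\{x_1=0\}\cap B_{3r}$. In forward time they leave $B_{10r}$ at points where $u_0>8r$. They never return to $B_{3r}$, because $u_0<4r$ there and $u_0$ increases along $\Xi$ outside $B_{2r}$. The same holds in backward time. For small $r$, they stay close to the orbit of $0$ under $\nabla u_0$, and so they lie outside $\bar X$ at two fixed times $\tau_-<0<\tau_+$. The flow therefore maps $(\tau_-,\tau_+)\times\Sigma$ diffeomorphically onto a tube that contains $\bar B_{2r}$ and has its ends outside $\bar X$.

In this tube, solve $\Xi\cdot\nabla\phi=\varpi$ with $\phi=0$ on $\Sigma$. The solution vanishes near the lateral boundary, so its extension by zero is smooth on $\bar X$. It also vanishes on $D_{1/10}$, because the orbits starting there reach $\Sigma$ without leaving $D_{1/4}$. Hence $\sigma=\sigma_*e^\phi$ satisfies $\nabla\cdot\sigma\nabla u=0$ in $X$.

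Define $\tilde u$ and $\tilde\sigma$ by the same formulas, with $\tilde U$, $\tilde\sigma_0$ and the same $\phi$. They differ from $u$ and $\sigma$ only in $D_{1/20}$. Near that set, the planar construction gives both the equation for $\tilde u$ and the equality of the power densities. So the data agree, and $\sigma\neq\tilde\sigma$ because $u\neq\tilde u$. Finally, every critical point of $u$ is a critical point of $u_0$.
\end{proof}

\begin{remark}
In this example $\|u-\tilde u\|_{C^1}$ is as small as we please. When $H>0$, the linear equation for $u-\tilde u$ derived in \cite[Section 3.1]{Bal} is thus strictly hyperbolic throughout $X$. The failure of uniqueness is due only to the lack of regularity.
\end{remark}

\section{Flexibility in dimension three and higher}\label{sec:flex}

In this section $n\geq3$ and $\alpha=\frac1{50}$.

\begin{theorem}[Flexibility]\label{thm:main}
Let $\sigma\in C^\infty(\bar X)$ be a conductivity, let $f$ be non-constant, and let $\eta>0$.
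\begin{itemize}
\item[(i)] For every ball $B\subset X$, there is a conductivity $\tilde\sigma\neq\sigma$, equal to $\sigma$ outside $B$, such that $\cM_f(\tilde\sigma)=\cM_f(\sigma)$ and $\|\tilde\sigma-\sigma\|_{C^\alpha(\bar X)}<\eta$.
\item[(ii)] For every positive continuous function $\sigma_1$ on $X$, there is a conductivity $\tilde\sigma\in C^\alpha(\bar X)$, equal to $\sigma$ near $\partial X$, such that $\cM_f(\tilde\sigma)=\cM_f(\sigma)$ and $|\tilde\sigma-\sigma_1|<\eta$ outside a set of measure less than $\eta$.
\end{itemize}
\end{theorem}

The underlying fact is that every state is a limit of solutions.

\begin{theorem}[$h$-principle]\label{thm:h}
Let $(u,Y)$ be a state on $\Omega$ with $Y=F(\nabla u)$ outside a compact subset of $\Omega$, and let $\eta>0$. Then \eqref{eq:0Lap} has a weak solution $\tilde u\in C^{1,\alpha}(\Omega)$ without critical points such that $|\tilde u-u|<\eta$ in $\Omega$ and $\tilde u=u$ outside a compact subset of $\Omega$.
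\end{theorem}

\subsection{Reduction of the defect}

To handle states that are far from being solutions, we work with an auxiliary metric. Let $g$ be a Riemannian metric, smooth near $\bar\Omega$, with $\Lambda^{-1}I\leq g\leq\Lambda I$. We write $\aver{\cdot,\cdot}$ and $\|\cdot\|$ for its inner product and norm, and $A^*=g^{-1}A^Tg$ for the adjoint of a matrix. The dot product and $|\cdot|$ remain Euclidean. Given a state, set
\[
p=\nabla u,\qquad\be=\frac{g^{-1}p}{\|g^{-1}p\|},\qquad R=\|g^{-1}p\|\,Y-\be .
\]
We call $R$ the \emph{defect}. By \eqref{eq:state},
\begin{equation}\label{eq:defect}
\aver{R,\be}=0,\qquad1+\|R\|^2=(g^{-1}p\cdot p)(gY\cdot Y).
\end{equation}
For $g=I$ we have $Y=F(p)+R/|p|$. A number $L\geq1$ is \emph{admissible} if $\dist(\supp R,\partial\Omega)\geq1/L$ and, in $\Omega$,
\[
|\nabla p|\leq L|p|,\quad|\nabla Y|\leq L|Y|,\quad|\nabla g|\leq L,\quad|\nabla^j\log H|\leq L^j\ \ (1\leq j\leq4).
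\]
If $R$ has compact support in $\Omega$, every sufficiently large $L$ is admissible.

\begin{proposition}\label{prop:step}
There are $C$ and $\delta_*>0$, depending only on $n$ and $\Lambda$, with the following property. Suppose that $\|R\|\leq\delta$, where $0<\delta\leq\delta_*$, and that $L$ is admissible. Put $\ell=\delta^{17/16}/L$. Then there is $\Phi\in\cG(\Omega)$ that moves points by at most $\ell$, is the identity at distance more than $n\ell$ from $\supp R$, and is such that the state $(u',Y')=\Phi^*(u,Y)$ satisfies
\[
\|R'\|\leq C\delta^{17/16}|\log\delta|^{1/2},\qquad|p'-p|\leq C\delta^{7/16}|p| .
\]
Moreover, $C\delta^{-5/4}L$ is admissible for the new state.
\end{proposition}

\begin{proof}
All constants depend only on $n$ and $\Lambda$. Set
\[
N=\lceil\delta^{-1/8}\rceil,\qquad a=\delta^{7/16},\qquad\eps=\delta^{17/16},\qquad\lambda=\frac a{\eps\ell}.
\]
We will superpose $O(N)$ waves of frequency about $\lambda$ and total amplitude $O(a)$. Errors of size $O(\eps)$ are acceptable. The parameters satisfy
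\begin{equation}\label{eq:param}
\sqrt{\delta N}\simeq a,\qquad\delta N^3\simeq\frac\eps a,\qquad\frac\delta{\sqrt N}\simeq\eps,\qquad\lambda\ell\simeq N^5,\qquad a^3+a\delta=O(\eps).
\end{equation}
Near $\supp R$, and over distances $O(\ell)$, the fields $g$, $\be$ and $R$ vary by $O(\eps)$. The fields $p$ and $Y$ vary by $O(\eps)$ relative to their size.

\emph{Step 1. Plane waves.} Fix a point $x$, and let $\Pi$ be the $g(x)$-orthogonal projection onto $\be(x)^\perp$. With $g$, $\be$ and $\Pi$ frozen at $x$, we define for a vector field $Z$
\begin{align*}
\cL_xZ&=\Pi\big(DZ+(DZ)^*\big)\be,\\
\cQ_x(Z)&=\Pi\Big((DZ)^2\be+2\aver{\be,DZ\,\be}(DZ)^*\be\Big)-\tfrac12\cL_x(DZ\,Z).
\end{align*}
Step 5 shows that these are the linear and quadratic effects of the flow of $Z$ on the defect. We also write $\cQ_x(\cdot,\cdot)$ for the symmetric bilinear form of $\cQ_x$.

Let $\omega\perp\be$ be a unit vector for $g(x)$, let $\tau>0$, and put
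\begin{equation}\label{eq:plane}
V(y)=\tau^{-1}(\be-\omega)\sin\theta(y),\qquad\theta(y)=\tau\aver{\be+\omega,y}+\varphi .
\end{equation}
Since $\aver{\be+\omega,\be-\omega}=0$, we have $\nabla\cdot V=0$, $DV\,V=0$ and $(DV)^2=0$. Also $DV\,\be=(\be-\omega)\cos\theta$ and $(DV)^*\be=(\be+\omega)\cos\theta$. Hence
\begin{equation}\label{eq:self}
\cL_xV=0,\qquad\cQ_x(V)=\omega+\omega\cos2\theta .
\end{equation}
The term $\omega$ will cancel the defect. The term $\omega\cos2\theta$ is the resonant second harmonic.

\emph{Step 2. Choice of the waves.} Choose $\chi\in C_c^\infty((-1,1)^n)$ such that the functions $\chi_k(x)=\chi(x/\ell-k)$, $k\in\mathbb Z^n$, satisfy $\sum\chi_k^2=1$. Extend $R$ by zero, and call $k$ a \emph{node} if $R(\ell k)\neq0$. We write $g_k$, $\be_k$, $\cL_k$ and $\cQ_k$ for the objects frozen at $\ell k$. Since $n\geq3$, we can write
\[
R(\ell k)=-d_k\bm_k,\qquad0<d_k\leq\delta,
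\]
and find a vector $\bm_k'$ such that $\be_k,\bm_k,\bm_k'$ are $g_k$-orthonormal.

To each node $k$ we attach a set $\mathcal I_k$ of $2N$ waves $V_i$ of the form \eqref{eq:plane}, frozen at $\ell k$. Their frequencies $\tau_i$ lie in $[1,2]$. Their directions $\omega_i$ form $N$ pairs
\[
\cos\vartheta\,\bm_k\pm\sin\vartheta\,\bm_k',\qquad\tfrac\pi6\leq\vartheta\leq\tfrac\pi3 .
\]
Two distinct waves are \emph{neighbors} if their nodes satisfy $|k-k'|_\infty\leq1$. We require that
\begin{equation}\label{eq:sep}
|\tau_i-\tau_j|\geq c/N,\qquad|\omega_i-\omega_j|\geq c/N\qquad\mbox{for all neighbors }i,j .
\end{equation}
To achieve this, we choose the finitely many numbers $\vartheta$ and $\tau_i$ one at a time. At each choice, at most $2\cdot3^nN$ earlier waves matter, and each of them excludes a set of length $O(c/N)$. So a choice exists if $c$ is small.

We have $\sum_{i\in\mathcal I_k}\omega_i=\nu_k\bm_k$ with $\nu_k\geq N$. For $i\in\mathcal I_k$, define the amplitude $\beta_i=\chi_k\sqrt{d_k/\nu_k}$. Then $\beta_i^2\leq\delta/N$ and
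\begin{equation}\label{eq:mean}
\sum_i\beta_i^2\omega_i=-\sum_k\chi_k^2R(\ell k)=-R+O(\eps).
\end{equation}

Next we choose the phases $\varphi_i\in\{0,\frac\pi2\}$ so that, for every node $k$,
\begin{equation}\label{eq:SZ}
\Big|\sum_{i\in\mathcal I_k}\omega_i\cos2\theta_i(y)\Big|\leq C\sqrt{N\log N}\qquad\mbox{for }y\in\lambda\supp\chi_k .
\end{equation}
A random choice attaches independent signs to the terms of this sum. By Hoeffding's inequality, at a given $y$ the sum exceeds $t$ with probability at most $Ce^{-ct^2/N}$. The sum has Lipschitz constant $O(N)$. By \eqref{eq:param}, the set $\lambda\supp\chi_k$ has a $\frac1N$-net with $O(N^{6n})$ points. A union bound, applied separately to each node, gives \eqref{eq:SZ}.

\emph{Step 3. Interactions.} For each unordered pair $\{i,j\}$ of neighbors, fix an order and let $k$ be the node of $i$. The product formulas for sines and cosines give
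\[
2\cQ_k(V_i,V_j)=\sum_\pm h^\pm\cos(\theta_i\pm\theta_j),
\]
with bounded constant vectors $h^\pm\perp\be_k$. Fix a sign. Write the $g_k$-gradient of $\theta_i\pm\theta_j$ as $\tau\be_k+\zeta$, with $\zeta\perp\be_k$. The frozen coefficients at the two nodes differ by $O(\eps)$, so
\[
\tau=\tau_i\pm\tau_j+O(\eps),\qquad\zeta=\tau_i\omega_i\pm\tau_j\omega_j+O(\eps),
\]
and
\[
\mathcal D:=\|\zeta\|^2-\tau^2=\mp\tau_i\tau_j\|\omega_i-\omega_j\|^2+O(\eps).
\]
By \eqref{eq:sep}, and since $\eps\simeq N^{-17/2}$, we have $|\tau|\geq c/N$ and $|\mathcal D|\geq c/N^2$. Set
\[
w^\pm=w_0\be_k+\frac{h^\pm-w_0\zeta}\tau,\qquad w_0=\frac{\aver{\zeta,h^\pm}}{\mathcal D}.
\]
Then $\aver{w^\pm,\tau\be_k+\zeta}=0$ and $\tau\Pi w^\pm+w_0\zeta=h^\pm$. In other words, the field $W_{ij}=\sum_\pm w^\pm\sin(\theta_i\pm\theta_j)$ satisfies
\begin{equation}\label{eq:cross}
\nabla\cdot W_{ij}=0,\qquad\cL_kW_{ij}=2\cQ_k(V_i,V_j).
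\end{equation}
Using $\|\zeta\|^2\leq\tau^2+|\mathcal D|$, we obtain
\begin{equation}\label{eq:w}
|w^\pm|\leq C\Big(\frac{\|\zeta\|+|\tau|}{|\mathcal D|}+\frac1{|\tau|}\Big)\leq CN^2\big(|\tau|+\|\zeta\|\big).
\end{equation}

\emph{Step 4. The diffeomorphism.} If $w\cdot\xi=0$, the field $w\sin(\xi\cdot y+\varphi)$ is the row divergence of the skew-symmetric matrix
\[
|\xi|^{-2}(\xi\otimes w-w\otimes\xi)\cos(\xi\cdot y+\varphi).
\]
So $V_i$ has a skew potential $\mathcal A_i$ of size $O(1)$. By \eqref{eq:w}, $W_{ij}$ and its skew potential $\mathcal A_{ij}$ have size $O(N^2)$. The same bounds hold for their derivatives of any fixed order. Define
\[
V=\sum_i\beta_i(x)V_i(y),\qquad W=\sum_{\{i,j\}}\beta_i(x)\beta_j(x)W_{ij}(y),
\]
and let $\mathcal A(x,y)$ be the corresponding sum of potentials, so that $\nabla_y\cdot\mathcal A=V+W$.

At a given $x$, only $O(N)$ amplitudes are non-zero, and they belong to pairwise neighboring waves. By \eqref{eq:param},
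\begin{equation}\label{eq:sizes}
V=O(a),\qquad\mathcal A=O(a),\qquad W=O(\delta N^3)=O(\eps/a).
\end{equation}
These bounds are unchanged by $y$-derivatives, and each $x$-derivative costs a factor $C/\ell$. Set
\[
Z(x)=\frac1{\lambda^2H(x)}\,\nabla\cdot\big(H(x)\mathcal A(x,\lambda x)\big).
\]
Since $\mathcal A$ is skew, $\nabla\cdot(HZ)=0$. Since $L\leq1/\ell$ and $a/(\lambda\ell)=\eps$,
\begin{equation}\label{eq:Z}
\lambda^{1-m}D^mZ(x)=D_y^m(V+W)(x,\lambda x)+O(\eps)=O(a),\qquad0\leq m\leq3 .
\end{equation}

Let $\Phi_t$ be the flow of $Z$, and let $\Phi=\Phi_1\in\cG(\Omega)$. It has the required support, and it moves points by at most $Ca/\lambda\leq\ell$. Gronwall's lemma gives, for $0\le t\le1$,
\[
|D\Phi_t-I|\leq Ca,\qquad|D^2\Phi_t|\leq Ca\lambda=C\delta^{-5/4}L .
\]
With $A=D\Phi$, we have $p'=A^T\,p\circ\Phi$ and $Y'=A^{-1}\,Y\circ\Phi$. The bound on $p'-p$ and the admissibility statement follow.

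We also need $A$ to second order. Taylor's formula in $t$ reads
\[
\Phi(x)=x+Z+\tfrac12DZ\,Z+\tfrac12\int_0^1(1-t)^2\big((Z\cdot\nabla)^2Z\big)\circ\Phi_t\,dt .
\]
Each term of $D\big((Z\cdot\nabla)^2Z\big)$ contains three factors $Z$ and three derivatives. So \eqref{eq:Z} gives
\begin{equation}\label{eq:A}
A=I+DZ+\tfrac12D(DZ\,Z)+O(a^3).
\end{equation}

\emph{Step 5. The new defect.} Fix $x$. Replacing $p\circ\Phi$ and $Y\circ\Phi$ by $p$ and $Y$ costs a relative error $O(\eps)$. Therefore
\[
R'=\|A^*\be\|\,\tilde R+O(\eps),\qquad\tilde R=A^{-1}(\be+R)-\frac{A^*\be}{\|A^*\be\|^2}.
\]
By \eqref{eq:defect}, $\tilde R$ is orthogonal to $A^*\be=\be+O(a)$. Thus $\|\tilde R\|\leq2\|\Pi\tilde R\|$. Writing $A=I+B$, we have
\begin{align*}
\Pi A^{-1}(\be+R)&=R-\Pi B\be+\Pi B^2\be+O(a^3+a\delta),\\
\Pi A^*\be/\|A^*\be\|^2&=\big(1-2\aver{\be,B\be}\big)\Pi B^*\be+O(a^3).
\end{align*}
Together with \eqref{eq:A} and \eqref{eq:param}, this yields
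\[
\Pi\tilde R=R-\cL_xZ+\cQ_x(Z)+O(\eps).
\]

Each term of $\cQ_x(Z)$ contains two factors $Z$ and two derivatives. By \eqref{eq:Z} and \eqref{eq:sizes},
\[
\cL_xZ=\cL_xV+\cL_xW+O(\eps),\qquad\cQ_x(Z)=\cQ_x(V)+O(\eps).
\]
On the right-hand sides the operators act in $y$, and the result is evaluated at $y=\lambda x$. In each term of the sums defining these right-hand sides, we replace the coefficients frozen at $x$ by those frozen at the relevant node. The total cost is $O(a\eps)$. By \eqref{eq:self} the linear terms in $V$ then vanish, and by \eqref{eq:cross} the terms in $W$ cancel all the interactions. What remains is
\[
\Pi\tilde R=R+\sum_i\beta_i^2\omega_i+\sum_i\beta_i^2\omega_i\cos2\theta_i(\lambda x)+O(\eps).
\]
The first two terms add up to $O(\eps)$ by \eqref{eq:mean}. The waves of one node have a common amplitude, so \eqref{eq:SZ} bounds the third term by
\[
C\frac\delta N\sqrt{N\log N}\leq C\eps|\log\delta|^{1/2}. \qedhere
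\]
\end{proof}

\subsection{Iteration and proof of the $h$-principle}

Since $7\cdot49>20\cdot17$, we can fix $b\in(1,\frac{17}{16})$ so close to $\frac{17}{16}$ that
\[
\kappa:=\frac7{16}(1-\alpha)-\frac{5b}{4(b-1)}\,\alpha>0 .
\]
After decreasing $\delta_*$, Proposition \ref{prop:step} gives $\|R'\|\leq\delta^b\leq\delta/2$.

\begin{lemma}\label{lem:iter}
Let $g=I$. Suppose that $|R|\leq\delta$, where $\delta>0$ is sufficiently small depending only on $n$. Let $L$ be admissible and let $M=\sup_\Omega|\nabla u|$. Then \eqref{eq:0Lap} has a weak solution $\tilde u$ in $\Omega$ without critical points, equal to $u$ outside a compact subset, such that
\[
|\tilde u-u|\leq CM\delta^{17/16}/L,\qquad\|\nabla\tilde u-\nabla u\|_{C^\alpha}\leq CML^\alpha\delta^\kappa .
\]
\end{lemma}

\begin{proof}
Iterating Proposition \ref{prop:step} gives states $(u_q,Y_q)$ with $|R_q|\leq\delta_q=\delta^{b^q}$. The admissible numbers are $L_0=L$ and
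\[
L_{q+1}=C\delta_q^{-5/4}L_q\leq C^{q+1}L\,\delta_q^{-\frac{5b}{4(b-1)}} .
\]
The lengths $\ell_q=\delta_q^{17/16}/L_q$ have sum at most $2\ell_0$. All modifications therefore take place within distance $2n\ell_0\leq1/(2L)$ of $\supp R$.

Since $\sum\delta_q^{7/16}$ is small, we have $\frac12|p|\leq|p_q|\leq2|p|$ for all $q$. Hence $|u_{q+1}-u_q|\leq2M\ell_q$. The compactly supported field $p_{q+1}-p_q$ is bounded by $CM\delta_q^{7/16}$, and its gradient is bounded by $CML_{q+1}$. By interpolation,
\[
\|p_{q+1}-p_q\|_{C^\alpha}\leq C^{q+1}ML^\alpha\delta_q^\kappa .
\]
Summing over $q$, we find that $u_q$ converges in $C^{1,\alpha}$ to a function $\tilde u$ with the stated bounds. The fields $Y_q=F(p_q)+R_q/|p_q|$ converge uniformly to $F(\nabla\tilde u)$. Since $\nabla\cdot(HY_q)=0$, the limit solves \eqref{eq:0Lap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Consider the matrix
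\[
\gamma=|p|^2\,Y\otimes Y+I-\frac{p\otimes p}{|p|^2}.
\]
Since $Y\cdot p=1$, it is positive definite and $\gamma p=|p|^2Y$. It equals $I$ wherever $Y=F(p)$. The metrics $g_s=(1-s)\gamma^{-1}+sI$, $0\leq s\leq1$, are thus Euclidean outside a compact subset of $\Omega$. They have a common bound $\Lambda$, and the defect of $(u,Y)$ for $g_0$ is zero.

Fix $\delta$ small enough for Lemma \ref{lem:iter} and for Proposition \ref{prop:step} with this $\Lambda$. By \eqref{eq:defect}, there is an integer $J$ with the following property: any state whose defect for $g_s$ is at most $\delta/2$ has defect at most $\delta$ for $g_{s+1/J}$. We can therefore apply Proposition \ref{prop:step} successively with the metrics $g_{1/J},g_{2/J},\dots,g_1=I$. Here we use that $\delta_*$ does not depend on the state. All the defects have compact support in $\Omega$. At each step we take $L$ so large that the potential changes by less than $\eta/(2J)$. Lemma \ref{lem:iter}, again with $L$ large, completes the proof.
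\end{proof}

\subsection{Conductivities with prescribed data}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ and $H$ be given by \eqref{eq:elliptic}, and let $Y=F(\nabla u)$ where $H>0$.

(i) Choose a ball $\Omega\Subset B$ with $H>0$ on $\bar\Omega$. Choose $Z\in C_c^\infty(\Omega;\Rm^n)$ with $\nabla\cdot(HZ)=0$ and $Z\cdot\nabla u\not\equiv0$, and let $\Phi_t$ be its flow. For small $t>0$, the states $\Phi_t^*(u,Y)$ have defect $O(t)$ and a common admissible $L$. Lemma \ref{lem:iter} gives solutions
\[
\tilde u_t=u\circ\Phi_t+O(t^{17/16})=u+t\,Z\cdot\nabla u+o(t),
\]
with $\nabla\tilde u_t\to\nabla u$ in $C^\alpha$ as $t\to0$. The conductivities \eqref{eq:newsigma} have the data of $\sigma$ and tend to $\sigma$ in $C^\alpha$. For small $t$ they differ from $\sigma$, because $\tilde u_t\neq u$.

(ii) Recall that $H>0$ almost everywhere. By Vitali's covering theorem, $X$ is covered, up to a set of small measure, by finitely many balls with disjoint closures in $X\cap\{H>0\}$, each of which carries the coordinates of Lemma \ref{lem:normal} for $(u,Y)$. It suffices to treat one such ball $\Omega$, with coordinates $y$.

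Near any $x^0\in\Omega$, equation \eqref{eq:0Lap} has a smooth solution $w$ with $H/|\nabla w|^2=\sigma_1$ at $x^0$. To obtain it, prescribe $w=0$ and $\partial_1w=(H/\sigma_1)^{1/2}(x^0)$ on the hyperplane $\{x_1=x_1^0\}$. This hyperplane is then space-like, and the local existence theorem for quasilinear wave equations applies; see \cite[Theorem 6.4.11]{Hor} and \cite[Section 3.2]{Bal}. By Vitali's theorem again, $\Omega$ is covered, up to a set of small measure, by finitely many balls $B_m\Subset\Omega$ with disjoint closures and the following properties. On $B_m$ there is a smooth solution $w_m$ with
\begin{equation}\label{eq:target}
\Big|\frac H{|\nabla w_m|^2}-\sigma_1\Big|<\eta ,
\end{equation}
and there are coordinates $y^m$ given by Lemma \ref{lem:normal} for the state $(w_m,F(\nabla w_m))$.

All these coordinates map $H\,dx$ to Lebesgue measure, so $\sum_m|y^m(B_m)|<|y(\Omega)|$. Take a fine cubic grid in $\Rm^n$. The cells contained in $y^m(B_m)$ fill most of that set. Their number, summed over $m$, is less than the number of cells contained in $y(\Omega)$. To each pair $(m,Q)$ with $Q\subset y^m(B_m)$ a cell, we can therefore assign a different cell $Q+\xi\subset y(\Omega)$. Choose a smooth compact convex body $Q'$ that lies in the interior of $Q$ and fills most of it. Put
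\[
K=(y^m)^{-1}(Q'),\qquad\psi_K=y^{-1}\circ(y^m+\xi).
\]
The sets $K$ are disjoint smooth closed discs that fill most of $\Omega$, and their images $\psi_K(K)$ are disjoint. Each $\psi_K$ preserves orientation and $H\,dx$. Near $K$,
\[
\psi_K^*(u,Y)=\big(w_m+\xi_1,\ F(\nabla w_m)\big).
\]

We apply the disc theorem \cite[Chapter 8, Section 3]{Hirsch} to slightly larger discs. It gives a diffeomorphism $\Psi$ of $\Omega$ that is the identity outside a compact subset and agrees with $\psi_K$ near each $K$. The form $\Psi^*(H\,dx)-H\,dx$ has integral zero and compact support in the connected open set $\Omega'=\Omega\setminus\bigcup K$. It thus has a compactly supported primitive in $\Omega'$. Moser's argument \cite{Moser} then gives a diffeomorphism $\Theta$, compactly supported in $\Omega'$, such that $\Phi=\Psi\circ\Theta\in\cG(\Omega)$.

The Euclidean defect of the state $\Phi^*(u,Y)$ vanishes near $\partial\Omega$ and near each $K$. So Theorem \ref{thm:h} applies on $\Omega'$. It gives a solution $\tilde u\in C^{1,\alpha}(\Omega)$ without critical points that equals $u$ near $\partial\Omega$ and satisfies $\nabla\tilde u=\nabla w_m$ on each $K\subset B_m$. By \eqref{eq:target}, the conductivity \eqref{eq:newsigma} has the required properties.
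\end{proof}

\begin{remark}
The exponent $\frac1{50}$ reflects our choice of parameters, and we do not claim that it is optimal. By Theorem \ref{thm:unique}(b), the supremum of the exponents for which Theorem \ref{thm:main} holds lies in $[\frac1{50},\frac13]$. We do not determine it. In part (ii), the upper and lower bounds of $\tilde\sigma$ and its H\"older norm depend on $\eta$. The proof requires a continuum of null directions, and so does not apply when $n=2$.
\end{remark}

\begin{remark}
Redundant measurements remove the ambiguity at every H\"older exponent. Suppose that two conductivities give the same matrix $(\sigma\nabla u_i\cdot\nabla u_j)$ for $n$ common voltages, and that this matrix is invertible throughout $X$. Let $U=(u_1,\dots,u_n)$. Then $D\tilde U=\rho\,DU\,O$, where $\rho=(\sigma/\tilde\sigma)^{1/2}$ and $O$ is continuous and orthogonal. Since $U=\tilde U$ on $\partial X$,
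\[
\int_X\det(DU+tD\tilde U)\,dx=(1+t)^n\int_X\det DU\,dx .
\]
The function $\det DU$ has a constant sign. Let $\mu$ be the probability measure proportional to $\det DU\,dx$. Comparing the coefficients of $t^n$ gives $\det O=1$ and $\int\rho^nd\mu=1$. Comparing those of $t$ gives $\int\rho\operatorname{tr}O\,d\mu=n$, and hence $\int\rho\,d\mu\geq1$. The case of equality in H\"older's inequality now yields $\rho=1$, that is, $\sigma=\tilde\sigma$.
\end{remark}

\end{document}
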